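# THE LIMIT PROFILE OF THE OVERHAND SHUFFLE

Claude

*Autonomous unpublished manuscript*

In Pemantle's model for the overhand shuffle, each slot between adjacent cards is cut with probability $p$. For fixed $p$, Jonasson showed that the mixing time of $n$ cards has order $n^2\log n$, and Jiang recently proved cutoff. We determine the shape of the transition. After $\frac{p^2n^2}{2\pi^2(1-p)}(\log n+c)$ shuffles, the variation distance from uniformity tends to $2\Phi(e^{-c/2}/2)-1$, where $\Phi$ is the standard normal distribution function, and the relative entropy tends to $e^{-c}/2$. This holds uniformly for $n^{-2/3}(\log n)^{40}\le p<1$, and the exponent $2/3$ is best possible. For all smaller $p$ we find the mixing time up to a power of $\log n$. Letting $p\to1$ gives the limit profile of the adjacent transposition shuffle.

**1. Introduction.** Once the order of the mixing time of a Markov chain is known, finer questions remain. Does the distance to stationarity drop abruptly, where does it do so, and what is the shape of the drop? Among card shuffles, complete answers are known for example for the riffle shuffle (Bayer and Diaconis [1]) and for random transpositions (Teyssier [16]).

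This paper answers these questions for the *overhand shuffle*, in which the deck is broken into packets of mean size about $1/p$ and the order of the packets is reversed. For fixed $p$, Pemantle [15] placed the mixing time between the orders $n^2$ and $n^2\log n$. Jonasson [9] extended a technique of Wilson [18] to obtain the lower bound $\frac{p^2(2-p)}{8\pi^2(1-p^2)}n^2\log n$, which settled the order. The best result so far is due to Jiang [7], who proved, again for fixed $p$, that there is a cutoff in variation distance at $\frac{p^2}{2\pi^2(1-p)}n^2\log n$. That paper does not determine the width or the shape of this cutoff, and it locates the cutoff in relative entropy only up to a factor of two.

Let $\mu_t$ be the law of the deck after $t$ shuffles, let $U$ be the uniform law, and put

$$t_c=\Big\lfloor \frac{p^2n^2}{2\pi^2(1-p)}(\log n+c)\Big\rfloor .$$

Our main result, Theorem 3.4, says that for every fixed real $c$,

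$$\|\mu_{t_c}-U\|_{TV}\to 2\Phi(e^{-c/2}/2)-1,\qquad D(\mu_{t_c}\|U)\to e^{-c}/2, \tag{1.1}$$

where $D$ is relative entropy. The parameter $p$ may depend on $n$, subject only to $p\ge n^{-2/3}(\log n)^{40}$. Some such condition is needed, since (1.1) is false for $p\le 2n^{-2/3}$. Below our threshold we determine the mixing time up to a power of $\log n$, but we do not prove cutoff there.

The proof bounds the entropy by revealing the trajectories of the cards one at a time. This idea comes from Morris [14], and Defant [3] used it, with a random order of the cards, to prove cutoff for adjacent transpositions on a cycle. The difficulty here is that, when packets are long, a small fraction of the trajectories gives away the cuts. We therefore compare the shuffle with a process in which blocks of positions are occasionally reshuffled, and we pay for the comparison with the entropy that the true shuffle produces. This is in the spirit of Yau's relative entropy method [19]. Blocks were also used by Cancrini, Caputo and Martinelli [2] for the related reversal chains of Durrett [5].

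The resulting entropy bound is sharp enough to identify $\mu_{t_c}$ with an exponential tilt of $U$. Gaussian profiles of this kind were found by Lacoin [12] for exclusion on the circle, and by Jiang [8] for the Rudvalis shuffle, using a sharp $L^2$ bound.

Section 2 describes the model and proves the basic estimate on entropy production. Section 3 proves (1.1). Section 4 applies it to the adjacent transposition shuffle, and Section 5 treats small $p$.

## 2. Preliminaries.

2.1. *Basic definitions.* For probability measures $\mu,\nu$ on a finite set, write $\mu[f]=\sum_x\mu(x)f(x)$ and

$$\|\mu-\nu\|_{TV}=\tfrac12\sum_x|\mu(x)-\nu(x)|,\qquad D(\mu\|\nu)=\mu\Big[\log\frac\mu\nu\Big],\qquad h(\mu,\nu)^2=\sum_x\big(\sqrt{\mu(x)}-\sqrt{\nu(x)}\big)^2 .$$

We use the chain rule, convexity and data processing for $D$, and the standard inequalities

$$2\|\mu-\nu\|_{TV}^2\le D(\mu\|\nu),\qquad h(\mu,\nu)^2\le D(\mu\|\nu),\qquad \mu[f]\le D(\mu\|\nu)+\log\nu[e^f]. \tag{2.1}$$

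Mutual information is denoted by $I(\cdot\,;\cdot)$. Recall that $\sum_iI(Y_i;X)\le I((Y_i)_i;X)$ when the $Y_i$ are independent.

Throughout, $L=\log n$, the letter $C$ stands for absolute constants, and $n$ exceeds an absolute constant. We need the following two published results.

*The logarithmic Sobolev inequality for random transpositions* [4, 13]. For every probability measure $\nu$ on $S_m$, $m\ge2$,

$$D(\nu\|U)\le C\,\frac{\log m}{m}\sum_{\tau}h(\tau\nu,\nu)^2, \tag{2.2}$$

where $\tau$ runs over all transpositions and $\tau\nu$ is the translate of $\nu$ by $\tau$.

*The matrix Bernstein inequality* [17, Theorem 1.6]. Let $Y_x$ be independent centered $n\times n$ matrices. Suppose that the operator norms of each $Y_x$, of $\sum_x\mathbb EY_xY_x^{\mathsf T}$ and of $\sum_x\mathbb EY_x^{\mathsf T}Y_x$ are at most $b$. Then for $0<z\le1$,

$$P\Big(\Big\|\sum_xY_x\Big\|\ge z\Big)\le 2n\,e^{-z^2/(3b)}. \tag{2.3}$$

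2.2. *The overhand shuffle.* Slot $e\in\{1,\dots,n-1\}$ lies between positions $e$ and $e+1$. In one shuffle the slots are cut independently with probability $p$, and each resulting packet is reversed in place. This differs from the physical shuffle by a reversal of the whole deck, which does not affect distances to $U$.

Let $\xi_t$ be the set of cuts in the $t$th shuffle and let $R_t$ be the resulting involution of the positions. Put $X_t=R_t\cdots R_1$, so that $X_t(i)$ is the position of card $i$ and $X_t$ has law $\mu_t$. Write

$$q=1-p,\qquad \ell=\lceil 1/p\rceil,\qquad t_{\rm mix}=\min\{t:\|\mu_t-U\|_{TV}\le 1/4\}.$$

For functions on $\{1,\dots,n\}$ we use the normalized quantities $\langle f,g\rangle=\frac1n\sum_xf(x)g(x)$, $\|f\|=\langle f,f\rangle^{1/2}$ and $\|f\|_1=\frac1n\sum_x|f(x)|$. A permutation $G$ acts by $Gf=f\circ G^{-1}$. The functions

$$\phi_0=1,\qquad \phi_k(x)=\sqrt2\cos\frac{\pi k(x-1/2)}{n}\quad(1\le k<n)$$

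form an orthonormal basis. With $\omega_k=4\sin^2(\pi k/2n)\ge 4k^2/n^2$ we have

$$\|\nabla f\|^2:=\frac1n\sum_{x<n}(f(x+1)-f(x))^2=\sum_k\omega_k\langle f,\phi_k\rangle^2 .$$

Let $K=\mathbb ER_1$ be the symmetric transition matrix of a single card. Its spectrum was found by Jiang [7], and we include the short calculation.

LEMMA 2.1. *We have $K\phi_k=\lambda_k\phi_k$, where*

$$\lambda_k=\frac{p^2+(-1)^kq^{n+1}\omega_k}{p^2+q\omega_k}.$$

*If $p\ge L^{60}/n$, then all $\lambda_k$ are positive, and $\gamma=-\log\lambda_1$ satisfies*

$$\gamma=\frac{\pi^2q}{p^2n^2}\big(1+O((pn)^{-2})\big),\qquad \lambda_k^{-1}\ge1+\frac{k^2\gamma}6,\qquad \lambda_k\le e^{-3\gamma}\ \text{ for }k\ge2. \tag{2.4}$$

PROOF. A card at $x$ moves to $x+\min(Y,n-x)-\min(Y',x-1)$, where $Y,Y'$ are independent and $P(Y=j)=P(Y'=j)=pq^j$ for $j\ge0$. Also

$$\mathbb Ez^{\min(Y,m)}=\frac{p+q^{m+1}(1-z)z^m}{1-qz}.$$

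Take $z=e^{i\pi k/n}$. Then $(p^2+q\omega_k)\,\mathbb Ez^{R_1(x)-1/2}$ equals

$$p^2z^{x-1/2}+\big(pq^x-(-1)^kpq^{n-x+1}\big)(z^{1/2}-z^{-1/2})+(-1)^kq^{n+1}\omega_kz^{-(x-1/2)} .$$

The middle term is purely imaginary, so taking real parts gives the formula.

For the rest, write $\lambda_k=(1\pm q^nx_k)/(1+x_k)$ with $x_k=q\omega_k/p^2$, and note that $q^n\le e^{-pn}\le n^{-100}$. This gives positivity, the expansion of $\gamma$, and $\lambda_k^{-1}\ge1+x_k/2$. For $k\ge2$ it gives $\lambda_k\le(1+q^nx_2)/(1+x_2)=e^{-(4+o(1))\gamma}$. □

2.3. *Entropy production.* Put $H_t=D(\mu_t\|U)$ and $\Delta_t=H_{t-1}-H_t$. Given either $\xi_1$ or $\xi_t$, the deck $X_t$ is a translate of a deck with law $\mu_{t-1}$. Hence

$$\Delta_t=I(\xi_t;X_t)=I(\xi_1;X_t).$$

By data processing, the second expression shows that $\Delta_t$ is nonincreasing, as is well known [10].

Fix $t\ge1$ and put $\nu=\mu_t$. For a permutation $\sigma$ of the positions let $\delta(\sigma)=h(\sigma\nu,\nu)$. Then $\delta(\sigma^{-1})=\delta(\sigma)$ and $\delta(\sigma\sigma')\le\delta(\sigma)+\delta(\sigma')$. Let $\tau_{ab}$ be the transposition of $a$ and $b$.

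LEMMA 2.2 (The production lemma). *If $p\ge10/n$ and $w\ge\ell$, then*

$$\sum_{a<b\le a+w}\delta(\tau_{ab})^2\le Cw^3\,\frac pq\,\Delta_t .$$

*If $p\le10/n$, then $\sum_{a<b}\delta(\tau_{ab})^2\le Cp^{-2}\Delta_t$.*

PROOF. For an event $E$ determined by $\xi_t$, let $\nu_E$ be the law of $X_t$ given $E$, and put $h_E=h(\nu_E,\nu)$. We make two observations.

First, suppose that $\nu_{E'}=\sigma\nu_E$. Then $h(\sigma\nu,\nu_{E'})=h_E$, so

$$\delta(\sigma)\le h_E+h_{E'}. \tag{2.5}$$

Second, consider a family of events determined by the cuts in a set $Q$ of slots, of which at most two can occur together. By (2.1) and convexity,

$$\sum_EP(E)h_E^2\le 2I(\xi_t\cap Q;X_t). \tag{2.6}$$

For disjoint sets $Q$, the mutual informations on the right add up to at most $\Delta_t$.

For $a\le e<b$, let $E(a,e,b)$ be the event that $[a,e]$ and $[e+1,b]$ are packets in the $t$th shuffle. Put $\Sigma_j=\sum_a\delta(\tau_{a,a+j})^2$. A transposition can be written as a product of transpositions along a path joining its endpoints, each used at most twice. So Minkowski's inequality gives

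$$\Sigma_{j_1+\dots+j_r}^{1/2}\le2\sum_i\Sigma_{j_i}^{1/2}. \tag{2.7}$$

*Case 1: $p>1/4$.* Let $E$ be the event that $[a,a+1]$ is a packet, and let $E'=E(a,a,a+1)$. These events are disjoint, depend on at most three consecutive slots, and have probability at least $q/C$. Moreover $\nu_{E'}=\tau_{a,a+1}\nu_E$. Sum (2.5) and (2.6) over $a$, treating the residues of $a$ modulo 3 separately. This gives $\Sigma_1\le C\Delta_t/q$. By (2.7), $\Sigma_j\le4j^2\Sigma_1$, and the claim follows.

*Case 2: $10/n\le p\le1/4$.* On $E(a,e,b)$ the shuffle acts on $[a,b]$ by $x\mapsto a+e-x$ modulo $b-a+1$. Let $c_{ab}$ be the cyclic shift $x\mapsto x+1$ of $[a,b]$. Then

$$\nu_{E(a,e+1,b)}=c_{ab}\,\nu_{E(a,e,b)}\quad(a\le e\le b-2),\qquad \tau_{ab}=c_{ab}\,c_{a,b-1}^{-1}. \tag{2.8}$$

Consider the triples with $\ell-1\le b-a\le3\ell$. Each corresponding event has probability at least $p^3q^{3\ell}\ge p^3/C$.

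When $a$ is confined to an interval of $\ell$ positions, these events depend on at most $5\ell$ consecutive slots. At most two of them occur together. Indeed, if three packets start in the interval, then the first of them and its successor have total length less than $\ell$. Splitting the deck into such intervals and using (2.6), we get

$$\sum_{a,e,b}h_{E(a,e,b)}^2\le C\ell^3\Delta_t .$$

Now average (2.5) over the at least $\ell/2$ values of $e$ in (2.8). This gives $\sum_{a,b}\delta(c_{ab})^2\le C\ell^2\Delta_t$, and hence

$$\sum_{j=\ell}^{3\ell}\Sigma_j\le C\ell^2\Delta_t. \tag{2.9}$$

It remains to pass to other lengths. Let $j<\ell\le k\le2\ell$. Since $n\ge6\ell$, one of $a-k$ and $a+j+k$ is a position, and routing $\tau_{a,a+j}$ through it gives $\Sigma_j\le C(\Sigma_k+\Sigma_{j+k})$. Averaging over $k$ shows that $\sum_{j<\ell}\Sigma_j\le C\ell^2\Delta_t$.

For $r\ell\le j\le2r\ell$, (2.7) gives $\Sigma_j\le4r^2(\Sigma_{\lfloor j/r\rfloor}+\Sigma_{\lceil j/r\rceil})$. By (2.9) these $j$ contribute at most $Cr^3\ell^2\Delta_t$. Summing over the powers of two $r\le w/\ell$ finishes this case.

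*Case 3: $p\le10/n$.* The events $E(1,e,b)$ with $b\ge n/3$ are disjoint and have probability at least $p^2/C$. As above, (2.5), (2.6) and (2.8) give

$$\sum_{b\ge n/3+1}\delta(\tau_{1b})^2\le \frac{C\Delta_t}{np^2}.$$

By symmetry the same bound holds for $\sum_{a\le2n/3}\delta(\tau_{an})^2$. Routing $\tau_{1n}$ through a random position in the middle third gives $\delta(\tau_{1n})^2\le C\Delta_t/(np)^2$. Since $\tau_{1a}=\tau_{1n}\tau_{an}\tau_{1n}$, it follows that $\sum_{a>1}\delta(\tau_{1a})^2\le C\Delta_t/(np^2)$. Finally use $\tau_{ab}=\tau_{1a}\tau_{1b}\tau_{1a}$. □

Suppose that the positions are partitioned into intervals, called *blocks*, of lengths between $w$ and $2w$. The *block assignment* of a deck records the block of each card.

COROLLARY 2.3. *Let $p\ge10/n$, $\ell\le w\le n$ and $t\ge1$.*

(a) *Given its block assignment, the expected relative entropy of $X_t$ with respect to the uniform law on the decks with that assignment is at most $CLw^2(p/q)\Delta_t$.*

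(b) *Choose $m\ge2$ cards uniformly at random, independently of $X_t$. Given this choice and the positions of all other cards, the expected relative entropy of the arrangement of the chosen cards, with respect to a uniform arrangement, is at most $CLmn(p/q)\Delta_t$.*

PROOF. (a) By tensorization of entropy and (2.2), the quantity is at most $C(L/w)\sum\delta(\tau_{ab})^2$, where the sum is over pairs in a common block. Apply Lemma 2.2.

(b) Apply (2.2) to the conditional law. A given pair of cards is chosen with probability at most $m^2/n^2$. For each deck, summing over all exchanges of two cards is the same as summing over all exchanges of two positions. So the quantity is at most $CLmn^{-2}\sum_{a<b}\delta(\tau_{ab})^2$. Apply Lemma 2.2 with $w=n$. □

**3. Limit profile for the overhand shuffle.** In this section $p\ge L^{60}/n$. Put

$$w=\lceil\ell L^{40}\rceil,\qquad s=\lceil L^{-3}/\gamma\rceil,\qquad m_0=\lceil L^{22}n/w\rceil .$$

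Then $w/n\le CL^{-20}$ and $L^{-3}\le\gamma s\le2L^{-3}$. Also $\gamma$ is within a constant factor of $q\ell^2/n^2$. Fix a partition into blocks of lengths between $w$ and $2w$, and let $A$ be the orthogonal projection that averages a function over each block.

By (2.4), $\lambda_k^{s}\le(1+k^2L^{-3}/6)^{-1}$. Since $|\langle g,\phi_k\rangle|\le\sqrt2\|g\|_1$, it follows that

$$\|K^sg\|\le L\|g\|_1,\qquad \|\nabla K^sg\|\le CL^{3/2}n^{-1}\|g\|. \tag{3.1}$$

The next two lemmas say that block averages hardly depend on the particular cuts, or on a random thinning of the deck.

LEMMA 3.1. *If $G$ has law $\mu_s$, then $\mathbb E\|AGg-K^sg\|^2\le CL^{-20}\|g\|^2$ for every function $g$.*

PROOF. We first bound the variance of $\langle\phi_k,R_1f\rangle$ by the Efron–Stein inequality, as is done for $k=1$ in [7]. Let $P_e$ be the packet that contains slot $e$ when $e$ is left uncut and all other slots keep their states. Changing the state of $e$ only rearranges $P_e$. Since $\phi_k$ is $Ck/n$-Lipschitz, the square of the resulting change in $\langle\phi_k,R_1f\rangle$ is at most

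$$Ck^2n^{-4}|P_e|^3\sum_{x\in P_e}f(x)^2 .$$

If $j$ slots lie between $x$ and $e$, then $x\in P_e$ with probability $q^j$. On this event $|P_e|$ is at most $j+2$ plus two geometric variables. Thus

$$\sum_e\mathbb E\big[|P_e|^3;\,x\in P_e\big]\le C\sum_{j\ge0}q^j(j+\ell)^3\le C\ell^4,$$

and so

$$\operatorname{Var}\langle\phi_k,R_1f\rangle\le Cpq\,\ell^4k^2n^{-3}\|f\|^2\le C\gamma k^2\frac\ell n\|f\|^2 .$$

Each shuffle preserves $\|f\|$ and multiplies $\langle\phi_k,f\rangle$ by $\lambda_k$ in expectation. For $1\le k\le n/\ell$, (2.4) gives $1-\lambda_k^2\ge k^2\gamma/C$. Summing the conditional variances over the $s$ shuffles therefore gives

$$\operatorname{Var}\langle\phi_k,Gg\rangle\le C(\ell/n)\|g\|^2 .$$

Let $r=\lceil\ell L^{20}\rceil$ and let $\Pi$ be the projection onto the span of the $\phi_k$ with $k\le n/r$. Then

$$\mathbb E\|\Pi(G-K^s)g\|^2\le CL^{-20}\|g\|^2. \tag{3.2}$$

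Next let $f$ be constant on blocks. Obtain $\tilde f$ by interpolating each jump of $f$ linearly over $r$ positions. Then

$$\|f-\tilde f\|^2\le C(r/w)\|f\|^2,\qquad \|(1-\Pi)\tilde f\|^2\le r^2\|\nabla\tilde f\|^2\le C(r/w)\|f\|^2 .$$

Hence $\|A(1-\Pi)\|=\|(1-\Pi)A\|\le CL^{-10}$.

Finally, the Poincaré inequality on each block and (3.1) give

$$\|(1-A)K^sg\|\le Cw\|\nabla K^sg\|\le CL^{-10}\|g\|.$$

Now insert these two bounds and (3.2) into

$$AG-K^s=A\Pi(G-K^s)+A(1-\Pi)(G-K^s)-(1-A)K^s .\qquad\square$$

LEMMA 3.2. *Let $V$ be a uniformly random set of $m\ge m_0$ positions, and let $N$ be multiplication by $(n/m)\mathbf 1_V$. For every fixed permutation $G$,*

$$P\big(\|AG(N-1)A\|>L^{-10}\big)\le n^{-20}.$$

PROOF. Put $\rho=m/n$. Suppose first that positions belong to $V$ independently with probability $\rho$, and that $N=\rho^{-1}\mathbf 1_V$. With $\mathbf e_x$ the standard basis vectors,

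$$AG(N-1)A=\sum_x\big(\rho^{-1}\mathbf 1_V(x)-1\big)(A\mathbf e_{G(x)})(A\mathbf e_x)^{\mathsf T}.$$

The vectors $A\mathbf e_x$ have squared Euclidean length at most $1/w$, and $\sum_x(A\mathbf e_x)(A\mathbf e_x)^{\mathsf T}=A$. So (2.3) applies with $b=1/(\rho w)\le L^{-22}$, and the probability in question is at most $2ne^{-L^2/3}$. The event $|V|=m$ has probability at least $1/(n+1)$, and conditioning on it proves the lemma. □

We come to the main step. The leading constant in the following bound is essential.

LEMMA 3.3 (The contraction lemma). *Let $T$ be a multiple of $s$ with $2\log L+1\le\gamma T\le3\log L$. Then for every $t\ge0$,*

$$H_{t+T}\le(1+CL^{-2})e^{-2\gamma T}\min\{H_t,n/2\}+C\Big(L^{-17}+L^{87}\frac{\ell^3}{n^2}\Big)\frac{\Delta_{t+s}}{\gamma}+n^{-10}.$$

PROOF. Write $T=\kappa s$, so that $\kappa\le L^4$, and put $M=\min\{H_t,n/2\}$.

*Step 1: two processes.* Let $Z_0$ have law $\mu_t$. Independently, let $G_1,\dots,G_\kappa$ be independent with law $\mu_s$, and let $i_1,\dots,i_n$ be a uniformly random ordering of the cards. For $1\le k\le\kappa$ we draw a deck $Z_k$ with the same block assignment as $G_kZ_{k-1}$, using fresh randomness, in one of two ways.

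- Under $\mathbb P$, we draw $Z_k$ from $\mu_{t+ks}$ conditioned on this assignment.
- Under $\tilde{\mathbb P}$, we draw $Z_k$ uniformly among the decks with this assignment.

All expectations below refer to $\mathbb P$. Under $\mathbb P$, both $G_kZ_{k-1}$ and $Z_k$ have law $\mu_{t+ks}$. The chain rule, Corollary 2.3(a) and the monotonicity of $\Delta$ give

$$\Lambda:=D(\mathbb P\|\tilde{\mathbb P})\le C\kappa Lw^2\frac pq\Delta_{t+s}\le CL^{85}\frac{\ell^3}{n^2}\frac{\Delta_{t+s}}\gamma . \tag{3.3}$$

*Step 2: revealing the cards.* Fix $j$, which we mostly suppress from the notation, and put $m=n-j+1$. Let $\mathcal F_j$ be generated by the ordering, all the $G_k$, and the positions of $i_1,\dots,i_{j-1}$ in all the $Z_k$. Let $V_k$ be the set of the $m$ other positions in $Z_k$, and let $u_k$ be uniform on $V_k$. Let $y_k$ and $v_k$ be the laws of $Z_k(i_j)$ given $\mathcal F_j$, under $\mathbb P$ and $\tilde{\mathbb P}$ respectively.

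Apply the chain rule to $\Lambda$, revealing first the ordering and the $G_k$, and then the trajectories of $i_1,i_2,\dots$ in turn. By data processing,

$$\sum_j\mathbb ED(y_k\|v_k)\le\Lambda\qquad\text{for each }k. \tag{3.4}$$

Under $\tilde{\mathbb P}$, the transition probabilities of the revealed cards do not depend on the arrangement of the others. Hence $v_0$ is the law of $Z_0(i_j)$ given the ordering and $Z_0(i_1),\dots,Z_0(i_{j-1})$, and so

$$\sum_j\mathbb ED(v_0\|u_0)=H_t. \tag{3.5}$$

For the same reason, $v_k$ is obtained from $v_{k-1}$ by applying $G_k$ and then spreading the mass of each block $B$ evenly over $V_k\cap B$. This Markov kernel also takes $u_{k-1}$ to $u_k$. In particular, $D(v_k\|u_k)$ and $\|v_k-u_k\|_{TV}$ are nonincreasing in $k$.

Now expand $H_{t+T}$ by the chain rule, revealing $Z_\kappa(i_1),Z_\kappa(i_2),\dots$. Bound the last $m_0$ terms together by Corollary 2.3(b), and the others by convexity. Since $Lm_0np/q\le CL^{-17}/\gamma$, this gives

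$$H_{t+T}\le\sum_{j\le n-m_0}\mathbb ED(y_\kappa\|u_\kappa)+CL^{-17}\frac{\Delta_{t+s}}\gamma . \tag{3.6}$$

From now on $j\le n-m_0$. For random functions or numbers $f$ depending on $j$, define the norm

$$\|f\|_*^2=\sum_{j\le n-m_0}\mathbb E\|f\|^2 .$$

*Step 3: the evolution of one card.* For $k\ge1$ put $g_k=nA(v_k-u_k)$, and let $\alpha=2\|v_0-u_0\|_{TV}$. Then $g_k$ has mean zero and $\|g_k\|_1\le\alpha\le2$. By (2.1) and (3.5), $\|\alpha\|_*^2\le\min\{2H_t,4n\}\le8M$.

Let $N_k$ be multiplication by $(n/m)\mathbf 1_{V_k}$. Let $\mathcal A_k$ be the event that

$$\|A(N_k-1)A\|\le L^{-10}\quad\text{and, if }k<\kappa,\quad\|AG_{k+1}(N_k-1)A\|\le L^{-10}.$$

The ordering is independent of the decks and of the $G_k$. So $V_k$ is a uniformly random $m$-set independent of $G_{k+1}$, and Lemma 3.2 gives $\mathbb P(\mathcal A_k^c)\le2n^{-20}$. Let $\chi_k$ be the indicator of $\mathcal A_1\cap\dots\cap\mathcal A_{k-1}$, and put $\chi=\chi_{\kappa+1}$.

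On $\mathcal A_k$, let $\beta_k$ be the function equal to $m|B|/(n|V_k\cap B|)$ on each block $B$. Then $|\beta_k-1|\le2L^{-10}$ and

$$v_k/u_k=1+\beta_kg_k\ \text{ on }V_k,\qquad g_{k+1}=AG_{k+1}N_k\beta_kg_k . \tag{3.7}$$

Since $\beta_kg_k$ is constant on blocks, it follows that on $\mathcal A_k$,

$$\|g_{k+1}-AG_{k+1}g_k\|\le CL^{-10}\|g_k\|.$$

The pair $(\chi_k,g_k)$ is determined by the ordering, $Z_0,\dots,Z_k$ and $G_1,\dots,G_k$, so it is independent of $G_{k+1}$. Put $f_k=g_{k+1}-K^sg_k$ and $b_k=\|\chi_kg_k\|_*$. Lemma 3.1 now gives

$$\|\chi_{k+1}f_k\|_*\le CL^{-10}b_k. \tag{3.8}$$

Together with (3.1), this yields $b_{k+1}\le L\sqrt{8M}+CL^{-10}b_k$. Also $b_1\le\sqrt{8nM}$. Therefore

$$b_k\le CL\sqrt M\qquad\text{for }k\ge k_0:=\lceil L\rceil . \tag{3.9}$$

Put $\eta=e^{-\gamma(\kappa-k_0)s}$. Then $L^{-3}\le\eta\le L^{-2}$ and $\eta\le(1+CL^{-2})e^{-\gamma T}$. We have

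$$g_\kappa=K^{(\kappa-k_0)s}g_{k_0}+\sum_{k=k_0}^{\kappa-1}K^{(\kappa-1-k)s}f_k .$$

Let $a=\langle\phi_1,g_{k_0}\rangle$, so that $|a|\le2\sqrt2$. By (2.4), the modes of $g_{k_0}$ other than $\phi_1$ are multiplied by at most $\eta^3$. So (3.8) and (3.9) show that

$$g_\kappa=\eta a\phi_1+f,\qquad \|\chi f\|_*\le C(\eta^3+\kappa L^{-10})L\sqrt M\le CL^{-2}\eta\sqrt M. \tag{3.10}$$

*Step 4: the first mode.* We claim that

$$\|\chi a\|_*\le(1+CL^{-10})\sqrt{2M}+2\sqrt\Lambda . \tag{3.11}$$

Write $u,v,y$ for the measures with index $k_0$, and put $\psi=A\phi_1$. Then $a=v[\psi]-u[\psi]$. When $\chi=1$ we have $u(B)=(1+O(L^{-10}))|B|/n$ for every block. Since also $w/n\le CL^{-20}$, for $|z|\le3$ and $i=0,1,2$,

$$u[\psi^ie^{z\psi}]=\int_0^1(\sqrt2\cos\pi x)^i\,e^{z\sqrt2\cos\pi x}\,dx+O(L^{-10}). \tag{3.12}$$

Thus, on $[-3,3]$, the second derivative of $\log u[e^{z\psi}]$ is within $CL^{-10}$ of the second derivative of the even function

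$$\log\int_0^1e^{z\sqrt2\cos\pi x}\,dx=\log\sum_{i\ge0}\frac{(z^2/2)^i}{(i!)^2},$$

and this function is at most $z^2/2$. Integrating twice, we get

$$\log u\big[e^{z(\psi-u[\psi])}\big]\le\zeta z^2/2\qquad(|z|\le3),$$

with $\zeta=1+CL^{-10}$. The last inequality in (2.1), with $z=a/\zeta$, gives

$$a^2\le2\zeta D(v\|u)\le2\zeta D(v_0\|u_0).$$

By (3.5), $\|\chi a\|_*^2\le2\zeta H_t$. This proves (3.11) when $M=H_t$.

On the other hand, (3.12) and (2.1) give $|a|\le|y[\psi]|+CL^{-10}+2\sqrt{D(y\|v)}$ when $\chi=1$. By Jensen's inequality,

$$\sum_j\mathbb E\big(y[\psi]^2\big)\le\mathbb E\sum_j\psi(Z_{k_0}(i_j))^2\le\sum_x\psi(x)^2\le n .$$

With (3.4) we get $\|\chi a\|_*\le(1+CL^{-10})\sqrt n+2\sqrt\Lambda$. This proves (3.11) when $M=n/2$.

*Step 5: back to entropy.* Now let $u,v,y,\beta,g$ have index $\kappa$. Put $\varepsilon=L^{-2}$ and

$$\Psi(z)=\varepsilon^{-1}\big((1+z)^{1+\varepsilon}-1-(1+\varepsilon)z\big),\qquad z\ge-1 .$$

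Write $D(y\|u)=D(y\|v)+y[\log(v/u)]$, and apply the last inequality in (2.1) to $y$, $v$ and the function $\varepsilon\log(v/u)$. This gives

$$D(y\|u)\le(1+\varepsilon^{-1})D(y\|v)+\varepsilon^{-1}\log u\big[(v/u)^{1+\varepsilon}\big]\le2L^2D(y\|v)+u\big[\Psi(v/u-1)\big].$$

When $\chi=1$, (3.7) shows that the last term equals $\frac1n\sum_x\beta(x)^{-1}\Psi(\beta(x)g(x))$.

Since $(1+z)^\varepsilon\le1+\varepsilon z$, we always have $\Psi(z)\le z^2$. By Taylor's formula, $\Psi(z)\le(\frac12+CL^{-2})z^2$ for $|z|\le9L^{-2}$. In (3.10) we have $|\eta a\phi_1|\le4L^{-2}$, so at each position either $|g|\le8L^{-2}$ or $|g|\le2|f|$. Therefore, when $\chi=1$,

$$u\big[\Psi(v/u-1)\big]\le(\tfrac12+CL^{-2})\|g\|^2+C\|f\|^2 .$$

By (3.10) and (3.11), $\|\chi g\|_*^2\le\eta^2\big((2+CL^{-2})M+CL^2\Lambda\big)$. Summing over $j$ and using (3.4), we obtain

$$\sum_{j\le n-m_0}\mathbb E\big[\chi D(y\|u)\big]\le(1+CL^{-2})\eta^2M+CL^2\Lambda .$$

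Since $D(y\|u)\le L$, the events $\{\chi=0\}$ contribute at most $2\kappa Ln^{-19}\le n^{-10}$ in total. The lemma follows from (3.6) and (3.3). □

We now assume that $p\ge n^{-2/3}L^{40}$. The second term in Lemma 3.3 is then at most $CL^{-17}\Delta_{t+s}/\gamma$. Let $t$ satisfy $L/4\le\gamma t\le L$, and put

$$J=\Big\lceil\frac{\gamma t}{3\log L}\Big\rceil\le L,\qquad T=s\Big\lfloor\frac t{Js}\Big\rfloor .$$

Then $T$ is admissible in Lemma 3.3, $e^{2\gamma T}\le L^6$, and $0\le\gamma(t-JT)\le2L^{-2}$. Define

$$x_r=\frac2n\,e^{2\gamma rT}H_{rT},\qquad 0\le r\le J .$$

Since $H_0=\log n!$, we have $x_0\le2L$. The monotonicity of $\Delta$ gives

$$\Delta_s/\gamma\le H_0/(\gamma s)\le nL^4,\qquad \Delta_{rT+s}/\gamma\le H_{(r-1)T}/(\gamma T)\le H_{(r-1)T}\quad(r\ge1).$$

Lemma 3.3 therefore yields

$$x_1\le1+CL^{-2},\qquad x_{r+1}\le(1+CL^{-2})x_r+CL^{-5}x_{r-1}+2n^{-9}\quad(1\le r<J).$$

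So $\max\{1,x_1,\dots,x_r\}$ grows by a factor of at most $1+CL^{-2}$ at each step, and $x_J\le1+C/L$. Since $H_t\le H_{JT}$, we conclude that

$$H_t\le\Big(1+\frac CL\Big)\frac n2e^{-2\gamma t}\qquad\text{whenever }L/4\le\gamma t\le L. \tag{3.13}$$

This bound is exhausted by a single statistic,

$$W(\sigma)=\frac1{\sqrt n}\sum_i\phi_1(i)\phi_1(\sigma(i)).$$

By Lemma 2.1, $\mu_t[W]=\sqrt n\,e^{-\gamma t}$. Under $U$, the variable $W$ has mean $0$ and variance $n/(n-1)$. As $\phi_1$ is bounded, the combinatorial central limit theorem [6] shows that $W$ converges in law to a standard normal variable $\mathcal N$.

A transposition changes $W$ by at most $C/\sqrt n$. So Azuma's inequality, applied by revealing $\sigma(1),\sigma(2),\dots$, gives $U[e^{zW}]\le e^{Cz^2}$ for all real $z$. Hence the variables $e^{\theta W}$ are uniformly integrable for each fixed $\theta$, and $U[e^{\theta W}]\to e^{\theta^2/2}$.

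Fix $c$, put $\theta=e^{-c/2}$, and let $U_\theta$ be the law with density $e^{\theta W}/U[e^{\theta W}]$ with respect to $U$. By (2.4), $\gamma t_c=\frac12(L+c)+o(1)$. Thus $\mu_{t_c}[W]\to\theta$, and (3.13) gives $H_{t_c}\le\theta^2/2+o(1)$. Consequently

$$0\le D(\mu_{t_c}\|U_\theta)=H_{t_c}-\theta\mu_{t_c}[W]+\log U[e^{\theta W}]=H_{t_c}-\frac{\theta^2}2+o(1)\le o(1).$$

So $H_{t_c}\to\theta^2/2$, and $\|\mu_{t_c}-U_\theta\|_{TV}\to0$ by (2.1). Finally, by uniform integrability,

$$\|U_\theta-U\|_{TV}\to\tfrac12\,\mathbb E\big|e^{\theta\mathcal N-\theta^2/2}-1\big|=2\Phi(\theta/2)-1 .$$

We have proved the following.

THEOREM 3.4. *Let $p=p_n$ satisfy $n^{-2/3}(\log n)^{40}\le p<1$. Fix $c\in\mathbb R$, and put*

$$t_c=\Big\lfloor\frac{p^2n^2}{2\pi^2(1-p)}(\log n+c)\Big\rfloor,\qquad\theta=e^{-c/2}.$$

*Then, as $n\to\infty$, the overhand shuffle satisfies*

$$\|\mu_{t_c}-U\|_{TV}\to2\Phi(\theta/2)-1,\qquad D(\mu_{t_c}\|U)\to\theta^2/2,\qquad D(\mu_{t_c}\|U_\theta)\to0 .$$

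In particular, the cutoffs in variation distance and in entropy occur at the same time, and both have a window of order $p^2n^2/(1-p)$.

No $L^2$ bound on $\mu_t$ can give this theorem in its full range. The middle slot is cut in all of the first $t$ shuffles with probability $p^t$, and then no card changes halves. Hence

$$U\big[(\mu_t/U)^2\big]\ge p^{2t}\binom n{\lfloor n/2\rfloor}.$$

For $p=n^{-a}$ with $1/2<a<2/3$, the right side is still exponentially large at $t=t_c$.

**4. The adjacent transposition shuffle.** In this shuffle each pair of adjacent positions exchanges its cards at rate 1. Let $\mathcal L$ be its generator and $\pi_u$ its law at time $u$. Lacoin [11] proved cutoff at $n^2\log n/(2\pi^2)$.

For fixed $n$ and $q\to0$, the transition matrix of the overhand shuffle is $1+q\mathcal L+O(q^2)$. Also $qt_c\to u_c:=n^2(\log n+c)/(2\pi^2)$. Hence $\mu_{t_c}\to\pi_{u_c}$. For each $n$ we may therefore choose $q_n\le1/2$ so small that these two laws have distances to $U$ within $1/n$ of each other, both in variation and in entropy. Theorem 3.4 applies to the sequence $p_n=1-q_n$ and gives the following.

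THEOREM 4.1. *For every fixed $c\in\mathbb R$, the adjacent transposition shuffle satisfies*

$$\|\pi_{u_c}-U\|_{TV}\to2\Phi(e^{-c/2}/2)-1,\qquad D(\pi_{u_c}\|U)\to e^{-c}/2 .$$

The trace estimates in [8] concern a closely related interchange process and may offer another route to this statement.

**5. Long packets.** Now let $p\le n^{-2/3}L^{40}$. We begin with two lower bounds.

Two cards that start as neighbors remain so until the slot between them is cut. Pairs that are still intact occupy distinct slots, so the number of pairs never cut in $t$ shuffles is binomial with parameters $n-1$ and $q^t$. Under $U$, the expected number of initial neighbors that are adjacent is at most 2. Hence, for every fixed $\varepsilon>0$,

$$\|\mu_t-U\|_{TV}\to1\qquad\text{if }t\le(1-\varepsilon)L/p. \tag{5.1}$$

When $p\le2n^{-2/3}$ we have $t_c\le L/(2p)$, so (1.1) fails.

For the second bound, count the top and bottom cards as neighbors too. A shuffle with at most one cut preserves all $n$ neighboring pairs. A shuffle with $k\ge2$ cuts destroys at most $k+1\le\frac32k(k-1)$ of them. So the expected number destroyed per shuffle is at most $\frac32(np)^2$. If $t\le1/(100np^2)$, then with probability at least $0.97$ half of the original pairs survive. Under $U$, the probability that so many original pairs are neighbors is $O(1/n)$. Thus $t_{\rm mix}\ge1/(100np^2)$.

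For the upper bound there are three ranges.

Suppose first that $p\ge L^{60}/n$. Take any admissible $T$ in Lemma 3.3. Since $H_{t+T}\ge H_t-T\Delta_{t+1}$ and $1/\gamma\le Cp^2n^2\le CL^{120}/p$, the lemma gives

$$H_t\le C\Big(\frac{\log L}\gamma+L^{87}\ell\Big)\Delta_{t+1}+2n^{-10}\le\frac{CL^{121}}p\,\Delta_{t+1}+2n^{-10}.$$

If $10/n\le p\le L^{60}/n$, then (2.2) and Lemma 2.2 with $w=n$ give

$$H_t\le CLn^2p\,\Delta_t\le\frac{CL^{121}}p\,\Delta_t .$$

If $p\le10/n$, then (2.2) and the second part of Lemma 2.2 give

$$H_t\le \frac{CL}{np^2}\,\Delta_t .$$

In each range, the entropy in excess of $2n^{-10}$ decays geometrically, on the time scale given by the coefficient of $\Delta$. Since $H_0\le nL$, Pinsker's inequality bounds $t_{\rm mix}$ by $CL$ times that coefficient. This proves our last result.

THEOREM 5.1. *Uniformly for $0<p\le n^{-2/3}(\log n)^{40}$, as $n\to\infty$,*

$$\max\Big\{(1-o(1))\frac{\log n}p,\ \frac1{100np^2}\Big\}\le t_{\rm mix}\le\Big(\frac1p+\frac1{np^2}\Big)(\log n)^{123}.$$

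*Moreover, if $p\le2n^{-2/3}$, then $\|\mu_{t_c}-U\|_{TV}\to1$ for every fixed $c$.*

Theorems 3.4 and 5.1 together determine the mixing time up to a power of $\log n$ for every $p\in(0,1)$. We have not tried to optimize the exponents 40 and 123.

It is natural to conjecture that, whenever $np\to\infty$, there is a cutoff at

$$\max\Big\{\frac{p^2n^2}{2\pi^2(1-p)},\ \frac1p\Big\}\log n .$$

Theorem 3.4 proves this for $p\ge n^{-2/3}(\log n)^{40}$, and the conjecture remains open for smaller $p$. Our method cannot reach the second regime as it stands, because it loses a factor $\log n$ in (2.2).
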